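\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}

\begin{document}

\title{Integrality Gaps for Unique Games on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hypercube is a basic constraint graph on which spectral algorithms for Unique Games are slow. Agarwal, Kindler, Kolla and Trevisan conjectured that semidefinite programming (SDP) with triangle inequalities solves the problem on this graph. We disprove the constant-factor form of their conjecture. On the hypercube with $N$ vertices, and with only two labels, the relaxation can underestimate the number of violated constraints by a factor $(\log N)^{\Omega(1)}$.

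The gap persists if every set of $(\log N)^{\Omega(1)}$ vectors is required to come from a distribution over labelings. As a consequence, we obtain $n$-point metrics of negative type that need distortion $(\log n)^{\Omega(1)}$ to embed in $\ell_1$, although all their subsets of size $(\log n)^{\Omega(1)}$ embed isometrically.

The proof is elementary. It rests on an identity for the values of a Boolean function on a square of the hypercube, which acts as an uncertainty principle in $\ell_1$.
\end{abstract}

\section{Introduction}

An instance of Unique Games consists of a graph, an alphabet, and a permutation of the alphabet for each edge. A labeling of the vertices satisfies an edge if the permutation maps the label of one endpoint to the label of the other. With two labels, an instance $\U$ is a choice of a sign $s_{xy}\in\{\pm1\}$ for each edge $\{x,y\}$, and the edge asks for $F(x)F(y)=s_{xy}$. We write $\opt(\U)$ for the smallest fraction of edges that a labeling violates. Minimizing this fraction is the signed form of {\sc Min-UnCut}.

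Khot \cite{Khot} conjectured that, over large alphabets, it is NP-hard to distinguish almost satisfiable instances from those in which few constraints can be satisfied. A proof was recently announced \cite{OAI-UG}. It remains to understand on which constraint graphs the problem is easy, and which algorithms solve it there.

Kolla \cite{Kolla} gave an algorithm whose running time is exponential in the number of large eigenvalues of the label-extended graph. On the Khot--Vishnoi instance \cite{KV}, which defeats the SDP with triangle inequalities, it takes only quasi-polynomial time. The hypercube $Q_D$, with $N=2^D$ vertices, lies at the other extreme. It has $N^{\Omega(1)}$ large eigenvalues, so enumeration takes time $\exp(N^{\Omega(1)})$.

Agarwal, Kindler, Kolla and Trevisan \cite{AKKT} showed that the basic SDP for two labels also has a large integrality gap on the hypercube. They conjectured that adding the triangle inequalities yields a polynomial time algorithm for Unique Games on this graph. Let $\sdp_r(\U)$ be the value of the SDP in which every $r$ vectors must come from a distribution over labelings (Section~\ref{sec:relax}). The case $r=3$ is the SDP with triangle inequalities. We consider the following form of the conjecture.

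\begin{conjecture}[Constant-factor form]\label{conj}
There is a constant $C$ such that $\opt(\U)\le C\cdot\sdp_3(\U)$ for every two-label instance $\U$ on a hypercube.
\end{conjecture}

We show that this is false.

\begin{thm}[Main]
There are constants $C,\epsilon_0>0$ with the following property. For all $0<\epsilon\le\epsilon_0$ and all integers $r\ge3$ and $D\ge(r/\epsilon)^{11}$, there is a two-label instance $\U$ on $Q_D$ such that
\[
\sdp_r(\U)\le C\epsilon
\qquad\text{and}\qquad
\opt(\U)\ge\frac{\epsilon^{2/3}}{C\sqrt{\ln(1/\epsilon)}}.
\]
\end{thm}

The instance uses every edge of the hypercube, with equal weights. The parameter $\epsilon$ may be a constant, and taking it to be a small negative power of $D$ gives a gap of $(\log N)^{\Omega(1)}$. If we may delete a $\sqrt\epsilon$ fraction of the edges, the exponent $2/3$ improves to $1/2$ (Theorem~\ref{thm:sub}). That exponent is optimal, since hyperplane rounding gives $\opt=O(\sqrt{\sdp_3})$ on every graph \cite{GW}.

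These results do not settle the complexity of Unique Games on the hypercube. We prove no computational hardness, and no lower bound for the sum-of-squares hierarchy. Two weaker readings of the conjecture in \cite{AKKT} also remain open. The triangle inequalities might improve on the square-root guarantee on the full hypercube, and they might give a guarantee there that is independent of the alphabet size.

\subsection{Comparison to Other Work on Unique Games}

Unique Games are easy on expanders \cite{AKKTSV}. Arora, Barak and Steurer \cite{ABS} combined enumeration with a graph decomposition to obtain a subexponential algorithm for all graphs. Sum-of-squares algorithms solve affine Unique Games on the {\em noisy} hypercube \cite{BBKSS}, where an edge resamples a constant fraction of the coordinates. That result uses small-set expansion, which $Q_D$ lacks. The closest work to ours is \cite{AKKT}, whose gap concerns the SDP without triangle inequalities.

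On general graphs, the SDP with triangle inequalities approximates {\sc Min-UnCut} within $O(\sqrt{\log n})$ \cite{ACMM}. Khot and Vishnoi \cite{KV} gave the first unbounded gaps for relaxations of this kind. For {\sc Sparsest Cut}, the Heisenberg group gives polylogarithmic gaps \cite{CKN}, and in fact a gap of order $\sqrt{\log n}$ \cite{NY}. A nearly matching gap for uniform demands was announced in \cite{OAI-SC}. Those results have much better exponents than ours, but they concern the triangle inequalities alone, on graphs designed for the purpose.

Relaxations in which larger sets of vectors are locally integral were studied in \cite{KS,RS}, and stronger bounds followed from the short code \cite{BGHMRS,KM}. The gaps in those papers are smaller than every fixed power of $\log n$. We obtain a fixed power of $\log n$ both for the gap and for the size of the sets. Unlike those papers, we do not require the distributions on different sets to agree beyond their pairwise moments.

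Several steps of our proof have precedents. The contrast between smooth and sharp partitions of a high-dimensional space underlies the counterexample to strong parallel repetition and the construction of spherical cubes \cite{Raz,KORW}. The use of two non-commuting motions to obstruct an embedding in $\ell_1$ is in the spirit of \cite{CKN}. We damp correlations at large distances as in \cite{CMM}, and we repair approximate local distributions by mixing, as in \cite{KS,RS}. To our knowledge, the instance and its soundness proof are new.

\subsection{Overview of Our Techniques: An Uncertainty Principle on Squares}

Write a vertex as $x=(z,w)$, and fix $m$ random linear forms $\xi_1,\dots,\xi_m$ in the $d$ coordinates of $z$. Edges that change $z$ ask for equal labels. The coordinates of $w$ are divided into $m$ groups, and an edge in group $p$ has sign $\sgn\,\xi_p(z)$. For each fixed $z$, the constraints in $w$ are satisfied by a character. The character depends on the signs of all the forms, while the other edges ask the labeling not to depend on $z$ at all.

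A vector solution can pass from one character to another by a gradual rotation. A step in $z$ then turns up to $m$ angles by about $d^{-1/2}$ each, at a cost of about $m/d$. The columns of the random matrix are almost orthogonal. As a result, squared distances grow linearly with Hamming distance at small scales, which is what local integrality requires.

A Boolean labeling cannot rotate. If it satisfies most edges in $w$, its derivatives in $w$ reveal most of the signs $\sgn\,\xi_p(z)$. Such a derivative can change along an edge in $z$ only if that edge or a parallel one is violated. An exact form of this statement shows that the violated edges at a vertex must carry all of the correlation between the derivatives and the forms. Few columns of a random matrix cannot do so, and the cost is about $\sqrt{m/d}$.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} defines the relaxations and the instance. Section~\ref{sec:main} proves the main theorem, and Subsection~\ref{sec:sub} treats subgraphs of the hypercube. Section~\ref{sec:metric} gives the application to metric embeddings.

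\section{Preliminaries}\label{sec:prelim}

\subsection{The Hypercube and Its Label-Extended Graph}

The vertices of $Q_D$ are the points of $\{\pm1\}^D$. We write $x^i$ for $x$ with coordinate $i$ negated, so the edges are the pairs $\{x,x^i\}$. Hamming distance is denoted by $\dist$.

The label-extended graph of a two-label instance has vertices $(x,b)$ with $b\in\{\pm1\}$, and joins $(x,b)$ to $(y,s_{xy}b)$. On functions that ignore $b$, its adjacency matrix acts as that of $Q_D$. It therefore has at least $\binom{D}{\lfloor\gamma D/2\rfloor}$ eigenvalues that are at least $(1-\gamma)D$. For fixed $0<\gamma<1$ this number is $N^{\Omega(\gamma)}$, whatever the signs are.

\subsection{Locally Integral Relaxations}\label{sec:relax}

\begin{definition}
A matrix $M$ indexed by the vertices is {\em $r$-locally integral} if, for every set $S$ of at most $r$ vertices, there are random signs $(X_x)_{x\in S}$ with $\E X_xX_y=M(x,y)$ for all $x,y\in S$. The {\em cost} of an edge $\{x,y\}$ under $M$ is $(1-s_{xy}M(x,y))/2$. The value $\sdp_r(\U)$ is the minimum average cost of an edge, over all positive semidefinite, $r$-locally integral matrices.
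\end{definition}

Such a matrix is the Gram matrix of unit vectors $v_x$. For $r\ge3$, squared distances among the vectors $\pm v_x$ satisfy the triangle inequality. Every labeling $F$ gives the feasible matrix $FF^T$, so $\sdp_r(\U)\le\opt(\U)$.

\subsection{Sums of Random Signs}

Let $\xi$ be a sum of $d$ independent uniform signs, divided by $\sqrt d$. Its values are spaced $2/\sqrt d$ apart, and each has probability at most $1/\sqrt d$. Also $\E\xi^2=1$ and $\E\xi^4\le3$. Hence, using H\"older's inequality for the second bound,
\begin{equation}\label{eq:signs}
\Pr[|\xi|\le t]\le t+d^{-1/2}
\qquad\text{and}\qquad
\E|\xi|\ge1/\sqrt3 .
\end{equation}
We also use Hoeffding's inequality. A sum of $k$ independent variables in $[-b,b]$ exceeds its mean by more than $t$ with probability at most $\exp(-t^2/(2kb^2))$.

\subsection{The Instance}\label{sec:instance}

Fix $\epsilon,r,D$ as in the main theorem. We use two further parameters,
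\[
\epsilon^{4/3}\le\mu\le\epsilon,
\qquad
\epsilon^{1/3}\le\eta\le1/100,
\]
whose values will be chosen at the end. Put
\[
m=\lceil\mu D\rceil,\qquad g=\lceil\mu^{-1/2}\rceil,\qquad \ell=mg,\qquad d=D-\ell .
\]
When $\epsilon_0$ is small, these satisfy
\begin{equation}\label{eq:params}
\sqrt\mu\le\ell/D\le4\sqrt\mu\le1/2,\qquad
\mu\le m/d\le4\mu,\qquad d^{-1/2}\le\epsilon\le\eta .
\end{equation}

Write a vertex as $x=(z,w)$, with $z\in\{\pm1\}^d$ and $w\in\{\pm1\}^\ell$. Partition the coordinates of $w$ into groups $G_1,\dots,G_m$ of size $g$, and set $\chi_p(w)=\prod_{i\in G_p}w_i$. Given a matrix $W\in\{\pm1\}^{m\times d}$ with columns $W^1,\dots,W^d$, define
\[
\xi_p(z)=\frac1{\sqrt d}\sum_{j=1}^dW_{pj}z_j .
\]

\begin{definition}[The instance $\U_W$]
An edge that changes a coordinate of $z$ is {\em horizontal}, and has sign $+1$. An edge at $(z,w)$ that changes a coordinate in $G_p$ is {\em vertical}, and has sign $\sgn\,\xi_p(z)$, where $\sgn\,0=1$. This vertical edge is {\em critical} if $|\xi_p(z)|<\eta$.
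\end{definition}

By \eqref{eq:signs}, at most a $2\eta$ fraction of the vertical edges are critical.

\subsection{Additional Notation}

Fix once and for all a smooth function $\phi:\mathbb R\to[0,\pi/2]$ that equals $\pi/2$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$. Define
\[
\alpha(t)=\phi(t/\eta),\qquad a(t)=\alpha'(t)^2 .
\]
Then $\alpha$ is $O(\eta^{-1})$-Lipschitz, while $a$ is bounded by $O(\eta^{-2})$ and is $O(\eta^{-3})$-Lipschitz. All constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Since $D\ge\epsilon_0^{-11}$, choosing $\epsilon_0$ small makes $D$ larger than any required constant.

\section{A Gap Instance on the Hypercube}\label{sec:main}

We restate the main theorem.

\begin{theorem}[Main]\label{thm:main}
For all $0<\epsilon\le\epsilon_0$, $r\ge3$ and $D\ge(r/\epsilon)^{11}$, there is a two-label instance $\U$ on $Q_D$ with
\[
\sdp_r(\U)=O(\epsilon)
\qquad\text{and}\qquad
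\opt(\U)=\Omega\!\left(\epsilon^{2/3}\big/\sqrt{\ln(1/\epsilon)}\right).
\]
\end{theorem}

\begin{corollary}
Conjecture~\ref{conj} is false. On the hypercube with $N$ vertices, the ratio $\opt/\sdp_3$ can be $\Omega\big((\log N)^{1/33}/\sqrt{\log\log N}\big)$. For $r=\lfloor(\log_2N)^{1/22}\rfloor$, the ratio $\opt/\sdp_r$ can be $\Omega\big((\log N)^{1/66}/\sqrt{\log\log N}\big)$.
\end{corollary}

\begin{proof}
Take $\epsilon=3D^{-1/11}$ for the first bound and $\epsilon=D^{-1/22}$ for the second.
\end{proof}

We have not tried to optimize these exponents.

\subsection{Proof of Theorem~\ref{thm:main}}

\textbf{Proof Overview.} We first choose a matrix $W$ with two properties. The first property shows that every labeling of $\U_W$ violates many edges (Lemma~\ref{lem:sound}). The second shows that an explicit vector solution of low cost is locally integral (Lemma~\ref{lem:complete}). We then choose $\mu$ and $\eta$ to balance the terms in its cost.

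\subsubsection{Choosing the Matrix $W$}

Let $B=C_1\eta^{-3}\sqrt{d\ln d}$ for a sufficiently large constant $C_1$. Call $z$ {\em good} if
\begin{equation}\label{eq:good}
\Big|\sum_{p=1}^ma(\xi_p(z))\,W_{pj}W_{pk}\Big|\le B
\qquad\text{for all }j\ne k .
\end{equation}
A vertex $(z,w)$ is good if $z$ is good.

\begin{claim}\label{cl:W}
There is a matrix $W\in\{\pm1\}^{m\times d}$ with both of the following properties.
\begin{enumerate}
\item For every $S\subseteq[d]$ of size $s\ge1$ and all signs $(\sigma_j)_{j\in S}$,
\[
\Big\lVert\sum_{j\in S}\sigma_jW^j\Big\rVert_1\le\Psi(s):=2m\sqrt s+2s\sqrt{m\ln(2ed/s)} .
\]
\item At most a $1/d$ fraction of the points $z$ are not good.
\end{enumerate}
\end{claim}

\begin{proof}
Choose the entries of $W$ independently and uniformly.

The norm in the first property is the maximum of $\sum_{p}\sum_{j\in S}y_p\sigma_jW_{pj}$ over $y\in\{\pm1\}^m$. For fixed $S,\sigma,y$, this is a sum of $sm$ independent signs. Take
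\[
t^2=4sm\big(m+s\ln(2ed/s)\big),
\]
so that $t\le\Psi(s)$. The sum exceeds $t$ with probability at most $e^{-2m}(2ed/s)^{-2s}$. There are at most $2^m(2ed/s)^s$ triples $(S,\sigma,y)$ with $|S|=s$. The first property therefore fails with probability at most $\sum_{s\ge1}(2e)^{-s}<1/4$.

For the second property, fix $z$ and $j\ne k$. The $m$ terms in \eqref{eq:good} are independent and are bounded by $O(\eta^{-2})$. If we omit coordinates $j$ and $k$ from $\xi_p(z)$, the $p$-th term has mean zero. The omission changes that term by $O(\eta^{-3}d^{-1/2})$. Since $m\le d$, the mean of the sum has absolute value $O(\eta^{-3}\sqrt d)$.

By Hoeffding's inequality, the sum lies within $O(\eta^{-2}\sqrt{m\ln d})$ of its mean, except with probability $2d^{-5}$. A union bound over the pairs shows that $z$ fails to be good with probability at most $d^{-3}$. By Markov's inequality, the second property fails with probability at most $d^{-2}$. So some $W$ has both properties.
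\end{proof}

Fix such a matrix from now on.

\subsubsection{Every Labeling Violates Many Edges}

For a labeling $F:\{\pm1\}^D\to\{\pm1\}$ and a coordinate $j$ of $z$, let $C_j(x)$ be the indicator of the event $F(x)\ne F(x^j)$. Thus $C_j(x)=1$ exactly when the horizontal edge $\{x,x^j\}$ is violated. Expectations in this part are over a uniform vertex $x=(z,w)$.

The next claim is where we use that $F$ is Boolean.

\begin{claim}[Square identity]\label{cl:square}
For every coordinate $i$ of $w$ and every coordinate $j$ of $z$,
\[
\E\big[z_j\,F(x)F(x^i)\big]=2\,\E\big[z_j\,C_j(x)\,F(x)F(x^i)\big].
\]
\end{claim}

\begin{proof}
We check the identity on each square $\{x,x^i,x^j,x^{ij}\}$, with $x$ chosen so that $z_j=1$. Put
\[
\Delta=F(x)F(x^i)-F(x^j)F(x^{ij}).
\]
Averaged over the square, the left side is $\Delta/2$, and the right side is $(C_j(x)+C_j(x^i))\Delta/2$. If $C_j(x)=C_j(x^i)$, then $\Delta=0$. Otherwise $C_j(x)+C_j(x^i)=1$.
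\end{proof}

\begin{lemma}\label{lem:sound}
A labeling of $\U_W$ that violates at most a $1/25$ fraction of the vertical edges violates an $\Omega\big(\sqrt{\mu/\ln(1/\mu)}\big)$ fraction of the horizontal edges.
\end{lemma}

\begin{proof}
Define the averaged derivatives
\[
Y_p(x)=\frac1g\sum_{i\in G_p}F(x)F(x^i)\in[-1,1].
\]
We bound $\sum_p\E[\xi_pY_p]$ from below and from above.

Let $V_p(x)$ be the fraction of the edges $\{x,x^i\}$, $i\in G_p$, that are violated. Then $\xi_pY_p=|\xi_p|(1-2V_p)$. By assumption, $\sum_p\E V_p^2\le\sum_p\E V_p\le m/25$. Cauchy--Schwarz gives $\sum_p\E[|\xi_p|V_p]\le m/5$. With \eqref{eq:signs}, we get
\begin{equation}\label{eq:lower}
\sum_{p=1}^m\E[\xi_pY_p]\ge m\Big(\frac1{\sqrt3}-\frac25\Big)\ge\frac m6 .
\end{equation}

For the upper bound, let $S(x)=\{j:C_j(x)=1\}$. Averaging Claim~\ref{cl:square} over $i\in G_p$ gives $\E[z_jY_p]=2\E[z_jC_jY_p]$. Therefore
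\begin{equation}\label{eq:upper}
\sum_{p=1}^m\E[\xi_pY_p]
=\frac2{\sqrt d}\,\E\sum_{p=1}^mY_p(x)\sum_{j\in S(x)}W_{pj}z_j
\le\frac2{\sqrt d}\,\E\Big\lVert\sum_{j\in S(x)}z_jW^j\Big\rVert_1 .
\end{equation}

Let $\beta$ be the fraction of horizontal edges that are violated, so that $\E|S(x)|=\beta d$. By \eqref{eq:lower} and \eqref{eq:upper}, $\beta>0$. The function $f(t)=t\sqrt{\ln(2e/t)}$, with $f(0)=0$, is increasing and concave on $[0,1]$. Hence $\Psi$, with $\Psi(0)=0$, is concave on $[0,d]$. Claim~\ref{cl:W} and Jensen's inequality give
\[
\frac m6\le\frac2{\sqrt d}\,\Psi(\beta d)=4m\sqrt\beta+4\sqrt{md}\,f(\beta).
\]
Since $m/d\ge\mu$, it follows that
\[
\frac1{24}\le\sqrt\beta+\frac{f(\beta)}{\sqrt\mu}.
\]
So either $\beta\ge48^{-2}$ or $f(\beta)\ge\sqrt\mu/48$. In both cases $\beta=\Omega\big(\sqrt{\mu/\ln(1/\mu)}\big)$.
\end{proof}

\subsubsection{The Vector Solution}

Write $\alpha_p(z)=\alpha(\xi_p(z))$. To the vertex $x=(z,w)$ we associate the unit vector
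\[
\psi_x=\bigotimes_{p=1}^m\big(\cos\alpha_p(z),\ \chi_p(w)\sin\alpha_p(z)\big).
\]
For $x=(z,w)$ and $x'=(z',w')$, let $P=\{p:\chi_p(w)\ne\chi_p(w')\}$. Then
\begin{equation}\label{eq:rho}
\rho(x,x'):=\langle\psi_x,\psi_{x'}\rangle
=\prod_{p\in P}\cos\big(\alpha_p(z)+\alpha_p(z')\big)
\prod_{p\notin P}\cos\big(\alpha_p(z)-\alpha_p(z')\big).
\end{equation}
Define
\[
K(x,x')=
\begin{cases}
\rho(x,x')\,e^{-\epsilon\,\dist(x,x')}&\text{if $x$ and $x'$ are good,}\\
0&\text{otherwise.}
\end{cases}
\]
Finally, set $M(x,x')=(1-\epsilon)K(x,x')$ for $x\ne x'$, and $M(x,x)=1$.

\begin{lemma}\label{lem:complete}
The matrix $M$ is positive semidefinite and $r$-locally integral. The average cost of a horizontal edge is $O(\epsilon+\mu/\eta)$. The average cost of a vertical edge that is not critical is $O(\epsilon)$.
\end{lemma}

\begin{proof}
The matrix $e^{-\epsilon\,\dist}$ is a tensor power of a positive semidefinite $2\times2$ matrix. So $K$ is an entrywise product of positive semidefinite matrices. The matrix $M$ is $(1-\epsilon)K$ plus a nonnegative diagonal, and is therefore positive semidefinite.

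Among the edges of either kind, an $O(1/d)$ fraction have an endpoint that is not good. These contribute $O(\epsilon)$ to each average. On every other edge, $M$ and $\rho$ differ by at most $2\epsilon$. It is thus enough to bound the costs under $\rho$.

On a vertical edge in group $p$, equation \eqref{eq:rho} gives $\rho=\cos2\alpha_p(z)$. If the edge is not critical, this equals $\sgn\,\xi_p(z)$, and the cost is zero.

On a horizontal edge,
\[
1-\rho(x,x^j)\le\frac12\sum_p\big(\alpha_p(z)-\alpha_p(z^j)\big)^2 .
\]
Each term is $O(1/(\eta^2d))$, and it vanishes unless $|\xi_p(z)|\le\eta+2/\sqrt d$. By \eqref{eq:signs} and \eqref{eq:params}, that event has probability $O(\eta)$. The average cost is therefore $O(m/(\eta d))=O(\mu/\eta)$.

Local integrality is proved next.
\end{proof}

\subsubsection{Local Integrality}

Put $T=r(\ln d)/\epsilon$ and $h=2T/\sqrt d$. The assumption $D\ge(r/\epsilon)^{11}$ gives $h\le\eta$. We first approximate $K$ on a set of small diameter.

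\begin{claim}\label{cl:cluster}
Let $R$ be a nonempty set of good vertices of diameter at most $T$. There are random signs $(X_x)_{x\in R}$ such that, for all $x,x'\in R$,
\[
\big|\E X_xX_{x'}-K(x,x')\big|=O\big(T^3\eta^{-3}d^{-1/2}\big).
\]
\end{claim}

\begin{proof}
Fix a vertex $(z^0,w^0)\in R$, and write
\[
\alpha_p^0=\alpha_p(z^0),\qquad a_p=a(\xi_p(z^0)),\qquad\kappa=\frac2d\sum_pa_p .
\]
Choose independent bits $b_p$ for $p\in[m]$, $c_j$ for $j\in[d]$, and $e_i$ for $i\in[D]$, with
\[
\E(-1)^{b_p}=\cos2\alpha_p^0,\qquad
\E(-1)^{c_j}=e^{-\kappa},\qquad
\E(-1)^{e_i}=e^{-\epsilon}.
\]
Define
\[
X_x=\prod_{p=1}^m\chi_p(w)^{b_p}\prod_{j=1}^dz_j^{c_j}\prod_{i=1}^Dx_i^{e_i}.
\]
Fix $x,x'\in R$. Let $P$ be as in \eqref{eq:rho}, and let $J=\{j:z_j\ne z'_j\}$. Both sets have size at most $T$. By independence,
\[
\E X_xX_{x'}=e^{-\epsilon\,\dist(x,x')}\,e^{-\kappa|J|}\prod_{p\in P}\cos2\alpha_p^0 .
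\]
It remains to compare $\rho(x,x')$ with $e^{-\kappa|J|}\prod_{p\in P}\cos2\alpha_p^0$.

The numbers $\xi_p(z)$, $\xi_p(z')$ and $\xi_p(z^0)$ are within $h$ of one another. In particular, $\delta_p:=\alpha_p(z)-\alpha_p(z')$ satisfies $|\delta_p|=O(h/\eta)$. We will use the fact that two products of numbers in $[-1,1]$ differ by at most the sum of the differences of their factors.

For $p\in P$, the factor $\cos(\alpha_p(z)+\alpha_p(z'))$ is within $O(h/\eta)$ of $\cos2\alpha_p^0\cdot\cos\delta_p$. For every $p$, we have $|\cos\delta_p-e^{-\delta_p^2/2}|\le\delta_p^4$. Hence
\begin{equation}\label{eq:step1}
\rho(x,x')=\exp\Big(-\frac12\sum_{p=1}^m\delta_p^2\Big)\prod_{p\in P}\cos2\alpha_p^0
+O\Big(\frac{Th}\eta+\frac{mh^4}{\eta^4}\Big).
\end{equation}

By the mean value theorem and the Lipschitz bound on $a$,
\begin{equation}\label{eq:step2}
\sum_p\delta_p^2=\sum_pa_p\big(\xi_p(z)-\xi_p(z')\big)^2+O(mh^3/\eta^3).
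\end{equation}
Now $\xi_p(z)-\xi_p(z')=\frac2{\sqrt d}\sum_{j\in J}W_{pj}z_j$. Expand the square, and apply \eqref{eq:good} at $z^0$ to the off-diagonal terms. This gives
\begin{equation}\label{eq:step3}
\sum_pa_p\big(\xi_p(z)-\xi_p(z')\big)^2
=\frac4d\sum_{j,k\in J}z_jz_k\sum_pa_pW_{pj}W_{pk}
=2\kappa|J|+O(T^2B/d).
\end{equation}

We have $m\le d$, $h\le\eta$ and $T\ge\ln d$. So every error term in \eqref{eq:step1}--\eqref{eq:step3} is $O(T^3\eta^{-3}d^{-1/2})$. The function $e^{-t}$ is $1$-Lipschitz for $t\ge0$, and the claim follows.
\end{proof}

We can now finish the proof of Lemma~\ref{lem:complete}. Let $S$ be any set of at most $r$ vertices. Link two good vertices of $S$ if their distance is at most $(\ln d)/\epsilon$. Each connected component has diameter at most $T$.

Apply Claim~\ref{cl:cluster} to each component, and multiply all the variables of that component by a fresh uniform sign. Give each vertex that is not good an independent uniform sign. For good vertices in different components, $\E X_xX_{x'}=0$ and $|K(x,x')|\le1/d$. Thus, for all distinct $x,x'\in S$, the error
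\[
\mathcal E(x,x')=K(x,x')-\E X_xX_{x'}
\]
has absolute value at most $\tau$, where $\tau=O(T^3\eta^{-3}d^{-1/2})$. Since $\eta^3\ge\epsilon$,
\begin{equation}\label{eq:small}
\frac{r^2\tau}\epsilon
=O\Big(\frac{(r/\epsilon)^5\ln^3D}{\sqrt D}\Big)
=O\big(D^{-1/22}\ln^3D\big)\le1 .
\end{equation}

To remove the error, consider the following function of $X'\in\{\pm1\}^S$, where the sum is over unordered pairs of distinct vertices:
\[
2^{-|S|}\Big(1+\frac{1-\epsilon}\epsilon\sum_{\{x,x'\}\subseteq S}\mathcal E(x,x')\,X'_xX'_{x'}\Big).
\]
It is nonnegative by \eqref{eq:small}, and it sums to one. Under this distribution,
\[
\E X'_xX'_{x'}=\frac{1-\epsilon}\epsilon\,\mathcal E(x,x')\qquad(x\ne x').
\]
Use $X$ with probability $1-\epsilon$, and $X'$ with probability $\epsilon$. The correlation of distinct vertices $x,x'$ is then exactly $(1-\epsilon)K(x,x')=M(x,x')$. So $M$ is $r$-locally integral.

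\subsubsection{Choosing the Parameters}

Take $\mu=\epsilon^{4/3}$ and $\eta=\epsilon^{1/3}$. By \eqref{eq:params}, the critical edges form an $O(\sqrt\mu\,\eta)$ fraction of all edges. Each has cost at most one. Lemma~\ref{lem:complete} therefore gives
\[
\sdp_r(\U_W)=O\big(\epsilon+\mu/\eta+\sqrt\mu\,\eta\big)=O(\epsilon).
\]

A labeling that violates more than a $1/25$ fraction of the vertical edges violates at least a $\sqrt\mu/25$ fraction of all edges. To any other labeling we apply Lemma~\ref{lem:sound}, noting that at least half of all edges are horizontal. In both cases the violated fraction is
\[
\Omega\Big(\sqrt{\mu/\ln(1/\mu)}\Big)=\Omega\Big(\epsilon^{2/3}\big/\sqrt{\ln(1/\epsilon)}\Big).
\]
This proves Theorem~\ref{thm:main}.\qed

\medskip
The bound on $\opt(\U_W)$ is tight up to the logarithmic factor, since a constant labeling violates only vertical edges. The instance is also not computationally hard. The first property in Claim~\ref{cl:W} can be checked in time $2^{O(D)}=\mathrm{poly}(N)$, and it certifies the lower bound. The relaxation misses this certificate because \eqref{eq:upper} involves all $D$ neighbors of a vertex at once.

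\subsection{Generalizing to Subgraphs of the Hypercube}\label{sec:sub}

The exponent $2/3$ comes from the cost of the critical edges. Deleting them gives the optimal exponent.

\begin{theorem}\label{thm:sub}
For all $0<\epsilon\le\epsilon_0$, $r\ge3$ and $D\ge(r/\epsilon)^{11}$, there is a two-label instance $\U$ on a subgraph of $Q_D$ that contains at least a $1-\sqrt\epsilon$ fraction of the edges, with
\[
\sdp_r(\U)=O(\epsilon)
\qquad\text{and}\qquad
\opt(\U)=\Omega\Big(\sqrt{\epsilon/\ln(1/\epsilon)}\Big).
\]
\end{theorem}

\begin{proof}
Take $\mu=\epsilon$ and $\eta=1/100$, and delete the critical edges of $\U_W$. They form at most a $1/50$ fraction of the vertical edges. By \eqref{eq:params}, they form at most a $\sqrt\epsilon$ fraction of all edges. Lemma~\ref{lem:complete} bounds the average cost of the remaining edges by $O(\epsilon)$.

Consider any labeling. Suppose first that the remaining vertical edges it violates make up more than $1/50$ of all vertical edges of $\U_W$. Then it violates an $\Omega(\sqrt\epsilon)$ fraction of the edges of $\U$. Otherwise, it violates at most $1/25$ of the vertical edges of $\U_W$, even if every deleted edge is counted as violated. Lemma~\ref{lem:sound} then applies.
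\end{proof}

\section{Locally $\ell_1$ Metrics of Negative Type}\label{sec:metric}

A finite metric has {\em negative type} if its distances are squared Euclidean distances. The vector solution above gives such a metric in which small subsets reveal nothing about the distortion of the whole space.

\begin{theorem}
For infinitely many $n$, there is an $n$-point metric of negative type with the following properties. Every subset of at most $\frac12(\log_2n)^{1/22}$ points embeds isometrically in $\ell_1$. Every embedding of the whole metric in $\ell_1$ has distortion
\[
\Omega\Big((\log n)^{1/44}\big/\sqrt{\log\log n}\Big).
\]
\end{theorem}

\begin{proof}
Use the construction of Theorem~\ref{thm:sub}, with $\epsilon=D^{-1/22}$ and $r=\lfloor D^{1/22}\rfloor$. Let $v_x$ be unit vectors with Gram matrix $M$. Off-diagonal entries of $M$ have absolute value less than one, so the $n=2^{D+1}$ vectors $\pm v_x$ are distinct. For two such vectors, put
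\[
\delta(u,v)=\tfrac14\norm{u-v}_2^2 .
\]
On any $r$ of the points, local integrality gives
\[
\delta(\sigma v_x,\sigma'v_y)=\Pr[\sigma X_x\ne\sigma'X_y]
\qquad(\sigma,\sigma'\in\{\pm1\}).
\]
So these points embed isometrically in $\ell_1$. Since $r\ge3$, it follows that $\delta$ is a metric of negative type.

Suppose that $\delta$ embeds in $\ell_1$ with distortion $L$. By the cut decomposition of $\ell_1$ metrics, there is a finite measure $\nu$ on subsets $A$ of the points such that
\[
\delta(u,v)\le\nu\{A:A\text{ separates }u\text{ and }v\}\le L\,\delta(u,v).
\]
For each subset, define a partial labeling
\[
F_A(x)=\mathbf 1_A(v_x)-\mathbf 1_A(-v_x)\in\{0,\pm1\}.
\]
Since $\delta(v_x,-v_x)=1$, we have $\nu\{A:F_A(x)\ne0\}\ge1$. If $F_A(x)\ne s_{xy}F_A(y)$, then $A$ separates $v_x$ from $s_{xy}v_y$, or it separates their negatives. Hence
\[
\nu\{A:F_A(x)\ne s_{xy}F_A(y)\}\le2L\,\delta(v_x,s_{xy}v_y).
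\]

We round by correlated sampling, as in \cite{KT}. Draw independent subsets with probability proportional to $\nu$, and give each vertex its first nonzero label. The edge $\{x,y\}$ can be violated only if the first subset that labels $x$ or $y$ has $F_A(x)\ne s_{xy}F_A(y)$. This has probability at most $2L\,\delta(v_x,s_{xy}v_y)$, which is $2L$ times the cost of the edge.

Averaging over the edges gives $\opt(\U)=O(L\epsilon)$. By Theorem~\ref{thm:sub},
\[
L=\Omega\Big(1\big/\sqrt{\epsilon\ln(1/\epsilon)}\Big)=\Omega\Big(D^{1/44}\big/\sqrt{\ln D}\Big).\qedhere
\]
\end{proof}

\end{document}
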